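\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\T{{\mathbb T}}
\def\M{{\mathfrak M}}\def\m{{\mathfrak m}}

\begin{document}
\title[Saving a full power on the minor arcs]{Saving a full power on the minor arcs in Vinogradov's mean value theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the minor arc moments of a Weyl sum of degree $n$ and length $N$ are smaller by a factor $N$ than the bound in Vinogradov's Mean Value Theorem, once the exponent exceeds the critical one by $O(n^{2/3})$. Weyl's inequality needs an excess of order $n^2$ for the same saving. The proof rests on a log-convexity inequality for the number of large values, viewed as a function of the length of the sum.
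\end{abstract}
\maketitle

\section{Introduction}

Fix $n\ge 3$ and put $K=\frac{n(n+1)}2$. For positive integers $s$ and $N$, let $J_{s,n}(N)$ count the solutions of
$$X_1^j+\ldots+X_s^j=X_{s+1}^j+\ldots+X_{2s}^j,\qquad 1\le j\le n,$$
in integers between $1$ and $N$. We identify $(\alpha_1,\ldots,\alpha_n)\in\T^n$ with the polynomial $f(x)=\alpha_1x+\ldots+\alpha_nx^n$, so that
$$J_{s,n}(N)=\int_{\T^n}|F(f;N)|^{2s}df,\qquad F(f;N)=\sum_{1\le x\le N}e(f(x)).$$
The main conjecture in Vinogradov's Mean Value Theorem is equivalent to
\begin{equation}\label{vmvt}
J_{K,n}(N)\lesssim_\epsilon N^{K+\epsilon}.
\end{equation}
It was proved by Wooley \cite{Wo3} for $n=3$ and by Bourgain, Demeter and Guth \cite{BDG} for $n\ge4$; see also \cite{Wo4}. It implies that $J_{s,n}(N)\sim C_{s,n}N^{2s-K}$ for $s>K$, where $C_{s,n}>0$ is the usual product of local densities. Our first result concerns the error in this formula.

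\begin{theorem}\label{main1}
Let $s>K$ be an integer and let $\theta=\frac{s-K}{65n^{2/3}}$. If $\theta\le1$ then
$$J_{s,n}(N)=C_{s,n}N^{2s-K}+O_\epsilon(N^{2s-K-\theta+\epsilon}).$$
If $\theta>1$ then, for some $\eta=\eta(s,n)>0$,
$$J_{s,n}(N)=C_{s,n}N^{2s-K}+O(N^{2s-K-1-\eta}).$$
\end{theorem}

The standard way to go past the critical exponent is to apply \eqref{vmvt} to $2K$ of the variables and a pointwise minor arc estimate to the others; see \cite[Section 7]{Wo1}, \cite[Section 5]{BDG} and \cite[Section 3.4]{Pi}. The Weyl exponent furnished by \eqref{vmvt} is $\frac1{n(n-1)}$, so this argument yields a value of $\theta$ of order $(s-K)/n^2$. We know of no better bound in the literature. Even the conjectured Weyl exponent $\frac1n$ would only raise this to order $(s-K)/n$.

Theorem \ref{main1} comes from an estimate for large values that uses the pointwise bound in a different way. Define the height
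$$H_N(f)=\min_{q\ge1}\max\big(q,\,N\|q\alpha_1\|,\ldots,N^n\|q\alpha_n\|\big),$$
the major arcs $\M_N=\{f:H_N(f)\le N^{1/3}\}$ and the minor arcs $\m_N=\T^n\setminus\M_N$. By \eqref{vmvt}, the set where $|F(f;N)|\ge\delta N$ has measure $\lesssim_\epsilon N^{-K+\epsilon}\delta^{-2K}$. Our main theorem gains a full power of $N$ on the minor arcs.

\begin{theorem}\label{main}
For all $N\ge1$ and $0<\delta\le1$ we have
$$\big|\{f\in\m_N:\;|F(f;N)|\ge\delta N\}\big|\lesssim N^{-K-1}\,\delta^{-2K-130n^{2/3}}.$$
\end{theorem}

Unlike decoupling, this has no analogue for sums with arbitrary coefficients, since a modulation moves the peak at the origin to any given point.

As another application, let $R_s(h)$ be the number of solutions of the Hilbert--Kamke system $X_1^j+\ldots+X_s^j=h_j$ $(1\le j\le n)$ with $1\le X_i\le N$. There are about $N^K$ vectors $h$ of the relevant size. The singular series $\mathfrak S_s(h)$ and the singular integral $\mathfrak J_s(h)$ are recalled in Section \ref{S4}.

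\begin{corollary}\label{HK}
If $s>K+65n^{2/3}$, there is $\eta>0$ such that
$$R_s(h)=\mathfrak S_s(h)\mathfrak J_s(h)N^{s-K}+O(N^{s-K-\eta})$$
for all $h\in\Z^n$ with at most $O(N^{K-1-\eta})$ exceptions.
\end{corollary}

These results fall short of the expected truth. Square root cancellation on the minor arcs would allow $2$ in place of $130n^{2/3}$ in Theorem \ref{main}, and we do not prove this. Nor do we obtain an asymptotic formula at $s=K$. The numerical constants have not been optimized, and they give an improvement on the standard argument only when $n$ is large.

\section{Notation}

We write $e(z)=e^{2\pi iz}$, and $\|z\|$ for the distance from $z\in\R$ to the nearest integer. The constants in $\lesssim$ and $O(\cdot)$ may depend on $n$ and $s$, and on $\epsilon$ where it appears. The Haar measure of $A\subset\T^n$ is $|A|$, and $\#$ denotes cardinality. The letters $p$ and $l$ stand for primes. From Section \ref{S5} on, the length $N$ need not be an integer.

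We regard $\T^n$ as the group of real polynomials of degree at most $n$, modulo constants and modulo $\Z[x]$. For $q\ge1$ and $r\in\Z$ let
$$T_{q,r}f(x)=f(qx+r).$$
This is a surjective endomorphism of $\T^n$. Its kernel consists of the $q^K$ polynomials $\sum_{j=1}^na_j(x-r)^j/q^j$ with $a_j\in\Z$. The binomial theorem gives
\begin{equation}\label{shift}
H_N(T_{1,r}f)\lesssim H_N(f),\qquad |r|\le N.
\end{equation}

Let $F^*(f;N)$ be the maximum of $|\sum_{x\in I}e(f(x))|$ over all intervals $I\subset[1,N]$. We put
$$U(N,\delta)=\{f:F^*(f;N)\ge\delta N\},\qquad U^\flat(N,\delta)=U(N,\delta)\cap\m_N,$$
$$\nu(N,\delta)=N^K|U(N,\delta)|,\qquad \nu^\flat(N,\delta)=N^K|U^\flat(N,\delta)|.$$
A Weyl sum varies little on a box with sides $N^{-1},\ldots,N^{-n}$, so $\nu(N,\delta)$ should be thought of as the number of peaks of relative height $\delta$.

\section{Overview of the method}

We keep $\delta$ fixed and let $N$ vary. There are three ingredients.

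The first is that peaks are inherited by progressions. If $D$ is much larger than $\delta^{-2}$ and $f$ is a peak of length $N$, the large sieve shows that $T_{p,r}f$ is a peak of length $N/D$ for most $p\sim D$ and most $r$. If different primes produced different peaks, we could conclude that $\nu$ drops by a factor of about $D$ between the lengths $N/D$ and $N$.

The second ingredient deals with coincidences between different primes. Two polynomials with a common restriction are restrictions of one polynomial on a progression $D$ times longer. Many coincidences force this polynomial to be a peak of length $DN$. The difficulty is that there are about $D^K$ candidates for it, far too many for the pigeonhole principle. We treat all of them at once by almost orthogonality. This requires cancellation in short sums to prime power moduli, which is the source of the exponent $\frac23$. The outcome is Theorem \ref{convex}: either $\nu$ drops by a factor of about $\delta^2D$, or it is log-convex at the three lengths $N/D$, $N$, $DN$.

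The third ingredient is an iteration. Log-convexity propagates slow decay from one scale to all larger scales. This is impossible, because there are no minor arc peaks once $N$ is a large power of $\delta^{-1}$. Hence the decay is fast at every scale.

The use of the large sieve in the first step is known as Elliott's inequality. The idea of combining it with dilations by many primes, and of gluing local phases into phases on longer intervals, comes from work on the Fourier uniformity of multiplicative functions by Matom\"aki, Radziwi{\l}{\l} and Tao \cite{MRT}, by these authors with Ter\"av\"ainen and Ziegler \cite{MRTTZ}, and by Walsh \cite{Wa1}, \cite{Wa2}. Here we need a form of the gluing that loses no power of $\delta$ in the number of peaks. The treatment of prime power moduli goes back to Postnikov \cite{Po}. Translations, as opposed to dilations, were used by Wooley \cite{Wo2}, \cite{Wo5} to gain on related mean values.

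\section{From large values to mean values}\label{S4}

We first recall the classical description of the arcs. Let $N$ be large. For $q\ge1$ and $a\in(\Z/q\Z)^n$ with $(q,a_1,\ldots,a_n)=1$, and for $\beta\in\R^n$, write $a(x)=\sum a_jx^j$, $\beta(x)=\sum\beta_jx^j$ and
$$c(q,a)=\frac1q\sum_{x=1}^qe\Big(\frac{a(x)}q\Big),\qquad I(\beta)=\int_0^1e(\beta(x))dx,$$
$$H=q\max(1,N|\beta_1|,\ldots,N^n|\beta_n|).$$
Each $f\in\M_N$ has a unique representation $f=a/q+\beta$ with $H\le N^{1/3}$. By \cite[Theorems 7.1--7.3]{Va}, for $0\le X\le N$ we have
\begin{equation}\label{approx}
F(f;X)=c(q,a)\int_0^Xe(\beta(x))dx+O(H),
\end{equation}
and for all $q,a,\beta$,
\begin{equation}\label{decay}
|c(q,a)|\lesssim_\epsilon q^{-\frac1n+\epsilon},\qquad |I(\beta)|\lesssim(1+|\beta|)^{-\frac1n}.
\end{equation}
The convergence exponents in Tarry's problem, due to Hua and to Arkhipov, Chubarikov and Karatsuba \cite[Theorems 1.3 and 2.4]{ACK}, give
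\begin{equation}\label{tarry}
\sum_{q,a}|c(q,a)|^{K+3}<\infty,\qquad\int_{\R^n}|I(\beta)|^{K+3}d\beta<\infty.
\end{equation}

By \cite[Theorem 1.6]{Wo1}, if $X$ is large and $|F(f;X)|> X^{1-\frac1{4n^2}}$ then $H_X(f)\le X^{\frac1{2n}}$. Now if $F^*(f;N)\ge N^{1-\frac1{5n^2}}$, some $X\le N$ has $|F(f;X)|\ge\frac12N^{1-\frac1{5n^2}}$, and then $H_N(f)\le(N/X)^nH_X(f)\lesssim N^{\frac7{10n}}$. Therefore, for large $N$,
\begin{equation}\label{weyl}
F^*(f;N)<N^{1-\frac1{5n^2}},\qquad f\in\m_N.
\end{equation}

In the rest of this section we assume Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{main1}]
We split $\m_N$ according to the size of $|F|$, and apply \eqref{vmvt}, \eqref{weyl} and Theorem \ref{main}. With $\delta$ running over dyadic values, this gives
$$\int_{\m_N}|F|^{2s}\lesssim_\epsilon N^{2s-K}\sum_{\delta\le N^{-1/(5n^2)}}\delta^{2s-2K}\min\big(N^\epsilon,N^{-1}\delta^{-130n^{2/3}}\big).$$
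Since $2s-2K=130\theta n^{2/3}$, we obtain
\begin{equation}\label{minor}
\int_{\m_N}|F|^{2s}\lesssim_\epsilon
\begin{cases}N^{2s-K-\theta+\epsilon},&\theta\le1,\\ N^{2s-K-1-\eta},&\theta>1.\end{cases}
\end{equation}

On the major arcs we have to expand to second order, as Vaughan and Wooley \cite{VW} did in Waring's problem. For $f=a/q+\beta$ write $N^{-1}F(f;N)=W+\rho$, where
$$W=\frac{c(q,a)}N\sum_{x=1}^Ne(\beta(x)),\qquad\rho=\frac1N\sum_{x=1}^N\Big(e\Big(\frac{a(x)}q\Big)-c(q,a)\Big)e(\beta(x)).$$
Partial summation gives $\rho=O(H/N)$. The midpoint rule gives $W=V+O(H^2/N^2)$, where
$$V=\frac{c(q,a)}N\int_{1/2}^{N+1/2}e(\beta(x))dx.$$
Consequently
\begin{equation}\label{taylor}
\frac{|F|^{2s}}{N^{2s}}=|V|^{2s}+2s|W|^{2s-2}\operatorname{Re}(\overline W\rho)+O\Big(|V|^{2s-2}\frac{H^2}{N^2}+\frac{H^{2s}}{N^{2s}}\Big).
\end{equation}
For fixed $q$ and $\beta$, the middle term sums to zero over $a$. Indeed, the substitution $a\mapsto a(\cdot+x)-a(x)$ shows that
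$$\sum_a|c(q,a)|^{2s-2}\,\overline{c(q,a)}\,e(a(x)/q)$$
does not depend on $x$, so it equals its average over $x$, which is $\sum_a|c(q,a)|^{2s}$.

Passing from $\beta$ to the coefficients of $\beta(Nx+\frac12)$, we find that
$$N^K\sum_{q,a}\int_{\R^n}|V|^{2s}d\beta=\sum_{q,a}|c(q,a)|^{2s}\int_{\R^n}|I(\beta)|^{2s}d\beta=:C_{s,n}.$$
In the same way, \eqref{decay} and \eqref{tarry} give, for $w\ge K+3$ and $R\ge1$,
\begin{equation}\label{tail}
N^K\sum_{q,a}\int_{H\ge R}|V|^{w}d\beta\lesssim_\epsilon R^{-\frac{w-K-3}n+\epsilon}.
\end{equation}
We apply this with $w=2s-2$ and dyadic $R\le N^{1/3}$ to the first error term in \eqref{taylor}, noting that $w-K-3\ge n$. For the second error term we use $|\M_N|\lesssim N^{\frac{n+1}3-K}$. To complete the main term we apply \eqref{tail} with $w=2s$. The result is
$$N^{K-2s}\int_{\M_N}|F|^{2s}=C_{s,n}+O_\epsilon(N^{-\frac32}+N^{-\frac\kappa3+\epsilon}),$$
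where
$$\kappa=\frac{2s-K-3}n=\frac{K-3}n+130\,\theta n^{-1/3}.$$
Here $\kappa>3$ if $n\ge7$, and $\kappa>3\theta$ if $n\le6$. Together with \eqref{minor}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{HK}]
Let
$$\mathfrak S_s(h)=\sum_{q,a}c(q,a)^se\Big(-\frac{a\cdot h}q\Big),\qquad\mathfrak J_s(h)=\int_{\R^n}I(\beta)^se\Big(-\sum_j\frac{\beta_jh_j}{N^j}\Big)d\beta.$$
The number $R_s(h)$ is the Fourier coefficient of $F^s$ at $h$. As $s\ge K+4$, it follows from \eqref{approx}--\eqref{tarry} that $\M_N$ contributes
$$\mathfrak S_s(h)\mathfrak J_s(h)N^{s-K}+O(N^{s-K-\frac1{4n}})$$
to it, uniformly in $h$. By Parseval's identity and \eqref{minor}, the contribution of $\m_N$ exceeds $N^{s-K-\eta/3}$ in absolute value for at most $O(N^{K-1-\eta/3})$ vectors $h$.
\end{proof}

\section{A few basic tools}\label{S5}

We will use two forms of almost orthogonality; see \cite{Mo}. The first is the large sieve. If $|b(x)|\le1$, $I\subset[1,N]$ is an interval and $Q^2\le N$, then
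\begin{equation}\label{sieve}
\sum_{p\le Q}p\sum_{r\bmod p}\Big|\sum_{\substack{x\in I\\x\equiv r\;(p)}}b(x)-\frac1p\sum_{x\in I}b(x)\Big|^2\lesssim N^2.
\end{equation}
The second is the Hal\'asz--Montgomery inequality. For vectors $b,v_1,\ldots,v_Z$ in a Hilbert space,
\begin{equation}\label{halasz}
\Big(\sum_{j=1}^Z|\langle v_j,b\rangle|\Big)^2\le\langle b,b\rangle\sum_{j,k=1}^Z|\langle v_j,v_k\rangle|.
\end{equation}

Next we describe the peaks on the major arcs.

\begin{lemma}\label{major}
Let $N$ be large and $\delta\ge N^{-1/2}$.

(i) If $f\in U(N,\delta)\cap\M_N$ then $H_N(f)\lesssim\delta^{-2n}$.

(ii) We have $\nu(N,\delta)\le\nu^\flat(N,\delta)+O(\delta^{-K-4})$.
\end{lemma}

\begin{proof}
Let $f=a/q+\beta\in U(N,\delta)\cap\M_N$. Some initial sum $F(f;X)$ has size at least $\delta N/2$. By \eqref{approx} there is a multiple $X\le N$ of $\delta N/8$ such that
$$X\,|c(q,a)|\,|I(X\beta_1,\ldots,X^n\beta_n)|\ge\frac{\delta N}4.$$
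By \eqref{decay} the left side is $O(NH^{-\frac1{2n}})$, which gives (i). For each of the $O(\delta^{-1})$ values of $X$, \eqref{tarry} and Chebyshev's inequality show that these $f$ form a set of measure $O(X^3(\delta N)^{-K-3})$. This gives (ii).
\end{proof}

Finally, we need cancellation for the elements of $\ker T_{l,0}$ on intervals that may be much shorter than their period $l^n$. We recall from \cite[Theorem 5]{Bo} a consequence of \eqref{vmvt}. Suppose that $g$ has degree at most $k$, where $k\ge3$, and that for some $2\le m\le k$ its coefficient of $y^m$ is a reduced fraction with denominator $q'$. Then
\begin{equation}\label{vinweyl}
\Big|\sum_{y=1}^Ye(g(y))\Big|\lesssim_{k,\epsilon}Y^{1+\epsilon}\Big(\frac1{q'}+\frac1Y+\frac{q'}{Y^m}\Big)^{\frac1{k(k-1)}}.
\end{equation}

\begin{lemma}\label{padic}
Let $l>n$ be prime, let $P$ be a nonzero element of $\ker T_{l,0}$, and let $i\ge1$ be an integer. For all integers $q,r$ with $l\nmid q$ and each interval $I$ of length at most $X$,
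$$\Big|\sum_{x\in I}e(P(qx+r))\Big|\lesssim X\big(l^{-1/2}+l^{-i^3/n^2}\big)+l^{4i}.$$
\end{lemma}

\begin{proof}
Let $l^j$ be the least common denominator of the coefficients of $P$, so that $1\le j\le n$. The coefficient of $x^m$ has denominator dividing $l^m$. Thus the reduction modulo $l$ of $l^jP$ has degree between $j$ and $n$. The same holds for the integer polynomial $Q(x)=l^jP(qx+r)$. Since $l>n$, each of $Q',\ldots,Q^{(j)}$ has at most $n$ roots modulo $l$.

Suppose that $j\le4i$. Then $e(Q(x)/l^j)$ has period at most $l^{4i}$, and it is enough to bound its mean. For $j=1$ the mean is $O(l^{-1/2})$ by Weil's bound. For $j\ge2$, writing $x=x_0+l^{j-1}y$ shows that only the roots of $Q'$ modulo $l$ contribute, so the mean is $O(l^{-1})$.

Suppose that $j>4i$. Put $Y=l^i$ and $k=\lceil j/i\rceil-1$, so that $4\le k\le n/i$. Apart from $O(Y^2)$ terms, $I$ is a union of blocks of $Y^2$ consecutive integers. Each block is the union of the progressions $\{x_0+Yy:1\le y\le Y\}$, with $x_0$ running over $Y$ consecutive integers. Modulo $1$ and up to a constant, the phase on such a progression is
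$$\sum_{m=1}^k\frac{Q^{(m)}(x_0)}{m!}\,\frac{y^m}{l^{j-im}}.$$
For all but a proportion $n/l$ of the $x_0$, the coefficient of $y^{k-1}$ has exact denominator $l^{j-i(k-1)}\in(Y,Y^2]$. As $k-1\ge3$, \eqref{vinweyl} bounds the sum over $y$ by $O(Y^{1-1/k^2})$, and $Y^{-1/k^2}\le l^{-i^3/n^2}$.
\end{proof}

\section{Transition to longer sums}

This section is devoted to the following inequality, which is the heart of the paper.

\begin{theorem}\label{convex}
Let $\delta>0$ be sufficiently small in terms of $n$. Let $D$ and $1\le i\le n$ be integers such that
\begin{equation}\label{hyp}
D\ge\delta^{-6},\qquad D^{i^3/n^2}\ge\delta^{-3},\qquad N\ge D^{6i}.
\end{equation}
Then
$$\nu(N,\delta)^2\lesssim\nu\Big(\frac ND,\frac\delta4\Big)\left[\nu\Big(2DN,\frac\delta{16}\Big)+\frac{\log D}{\delta^2D}\,\nu(N,\delta)\right].$$
If in addition $N\ge\delta^{-20n}$, the same inequality holds with $\nu^\flat$ in place of $\nu$ throughout.
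\end{theorem}

We prove the two statements together. Put $M=2DN$ and
$$A_-=U(N/D,\delta/4),\qquad A=U(N,\delta),\qquad A_+=U(M,\delta/16).$$
For the second statement, which we call the minor arc case, we replace $U$ by $U^\flat$ in these three definitions. Let
$$\Omega=\{(p,r):\;D<p\le2D,\;-p<r\le0\},$$
so that $\#\Omega\gtrsim D^2/\log D$. For $\omega\in\Omega$ and $g\in\T^n$, let
$$m_\omega(g)=\#\{f\in A:\;T_\omega f=g\}.$$

Lemma \ref{padic} will be used in the following form. Let $D<l\le2D$ and $0\neq P\in\ker T_{l,0}$. If $J$ is an interval of length at most $X$, $l\nmid q$ and $X/q\ge N/(2D)$, then
\begin{equation}\label{orth}
\Big|\sum_{\substack{x\in J\\x\equiv a\;(q)}}e(P(x))\Big|\lesssim\delta^3\frac Xq.
\end{equation}
This follows from \eqref{hyp}, since $l^{4i}\lesssim D^{6i-3/2}\le\delta^3N/D$.

\begin{lemma}\label{list}
For all $\omega$ and $g$ we have $m_\omega(g)\lesssim\delta^{-2}$.
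\end{lemma}

\begin{proof}
Let $\omega=(l,r)$ and $Z=m_\omega(g)$. The polynomials being counted have the form $f_0(x)+P_j(x-r)$, with distinct $P_j\in\ker T_{l,0}$. Each has a sum of size at least $\delta N$ over an interval $I_j\subset[1,N]$. Apply \eqref{halasz} in $\ell^2([1,N])$ to $b=e(-f_0)$ and $v_j=1_{I_j}e(P_j(\cdot-r))$. By \eqref{orth} with $q=1$,
$$Z^2\delta^2N^2\lesssim N(ZN+Z^2\delta^3N).$$
The last term is absorbed on the left, because $\delta$ is small.
\end{proof}

\begin{lemma}\label{down}
If $f\in A$, then $T_\omega f\in A_-$ for at least half of the $\omega\in\Omega$.
\end{lemma}

\begin{proof}
Choose $I\subset[1,N]$ with $|\sum_{x\in I}e(f(x))|\ge\delta N$. By \eqref{sieve}, all but $O(D\delta^{-2})$ pairs $(p,r)\in\Omega$ satisfy
$$\Big|\sum_{y:\;py+r\in I}e(f(py+r))\Big|\ge\frac{\delta N}{2p}\ge\frac\delta4\cdot\frac ND.$$
Here $1\le y\le N/p+1\le N/D$. Hence $T_{p,r}f\in U(N/D,\delta/4)$ for these pairs. Since $D\ge\delta^{-6}$, the exceptions form a small proportion of $\Omega$.

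In the minor arc case it remains to show that at most one prime $p$ admits an $r$ with $T_{p,r}f\in U(N/D,\delta/4)\cap\M_{N/D}$. Suppose that $(p,r)$ and $(p',r')$ have this property and $p\ne p'$. Choose $0\le r_0<pp'$ congruent to $r$ modulo $p$ and to $r'$ modulo $p'$. Write $T_{1,r_0}f=\sum\alpha_jx^j$ and $R=\delta^{-2n}$. By Lemma \ref{major}(i) and \eqref{shift}, there are $q,q'\lesssim R$ and integers $a_j,a_j'$ with
$$\Big|\alpha_j-\frac{a_j}{qp^j}\Big|+\Big|\alpha_j-\frac{a'_j}{q'(p')^j}\Big|\lesssim RN^{-j},\qquad1\le j\le n.$$
We have $R^3\le N^{3/10}$ and $D^2\le N^{1/3}$, so the two fractions are too close to be distinct. Their common value has denominator dividing $qq'$. Using \eqref{shift} again, we get $H_N(f)\lesssim R^3\le N^{3/10}$. This contradicts $f\in\m_N$.
\end{proof}

The next lemma says that, with few exceptions, coincidences between restrictions are caused by longer peaks. It is essential that no power of $\delta$ multiplies the first term on the right.

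\begin{lemma}\label{glue}
For each $f\in A$ and each $\omega'=(l,u)\in\Omega$,
$$\frac1{\#\Omega}\sum_{\omega\in\Omega}m_{\omega'}(T_\omega f)\le\#\{g\in A_+:\;T_{l,0}g=f\}+O\Big(\frac{\log D}{\delta^2D}\Big).$$
\end{lemma}

\begin{proof}
By Lemma \ref{list}, the pairs $\omega=(p,r)$ with $p=l$ contribute $O(D\delta^{-2})$ to the sum. This is acceptable, so from now on $p\neq l$.

Put $z=lr-pu$. Then $|z|\le4D^2$ and $T_{l,u}T_{p,z}=T_{p,r}T_{l,0}$. Thus $T_{p,z}$ maps the fiber $T_{l,0}^{-1}(f)$ into the fiber $T_{l,u}^{-1}(T_{p,r}f)$. It does so injectively, since the kernels of $T_{p,z}$ and $T_{l,0}$ have coprime orders. Both fibers have $l^K$ elements, so the map is a bijection. Therefore
$$m_{\omega'}(T_\omega f)=\#\{g:\;T_{l,0}g=f,\;T_{p,z}g\in A\}.$$
We count the pairs $(\omega,g)$ that arise in this way.

If $g\in U(M,\delta/16)$ then $g\in A_+$. This needs a word only in the minor arc case. There $g\in\M_M$ would imply $H_N(f)\le H_M(g)\lesssim\delta^{-2n}\le N^{1/10}$, by Lemma \ref{major}(i), whereas $f\in\m_N$. The pairs with $g\in A_+$ account for the first term in the lemma. Let $(\omega_j,g_j)$, $1\le j\le Z$, be the remaining pairs. It suffices to prove that
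\begin{equation}\label{Z}
Z\lesssim D\delta^{-2}.
\end{equation}

Fix $g_0\in T_{l,0}^{-1}(f)$. Write $g_j=g_0+P_j$ with $P_j\in\ker T_{l,0}$, and $\omega_j=(p_j,r_j)$. The condition $T_{p,z}g\in A$ gives a large sum along the class $lr$ modulo $p$, in which only $O(D)$ terms lie outside $[1,M]$. So there are intervals $J_j\subset[1,M]$ with
$$\Big|\sum_{\substack{x\in J_j\\x\equiv lr_j\;(p_j)}}e(g_j(x))\Big|\ge\frac{\delta N}2.$$
On the other hand, $g_j\notin U(M,\delta/16)$ gives $\frac1{p_j}|\sum_{x\in J_j}e(g_j(x))|\le\frac{\delta N}8$. In $\ell^2([1,M])$, define
$$b=e(-g_0),\qquad\psi_j(x)=1_{x\equiv lr_j\;(p_j)}-\frac1{p_j},\qquad v_j=1_{J_j}\psi_j\,e(P_j).$$
Then $|\langle v_j,b\rangle|\ge\delta N/4=\delta M/(8D)$. We fix $j$ and estimate $|\langle v_j,v_k\rangle|$ in four cases. Note that the classes $lr_j$ and $lr_k$ are distinct when $p_j=p_k$ and $\omega_j\ne\omega_k$.

\medskip
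(1) If $k=j$, it is $O(M/D)$.

\medskip
(2) If $\omega_k=\omega_j$ and $P_k\ne P_j$, we expand $\psi_j^2$ and apply \eqref{orth} to get $O(\delta^3M/D)$. By Lemma \ref{list} there are $O(\delta^{-2})$ such $k$.

\medskip
(3) Let $\omega_k\neq\omega_j$ and $P_k=P_j$. If $p_k=p_j$, the triangle inequality gives $O(M/D^2)$, and there are $O(D)$ such $k$. If $p_k\ne p_j$, then over a period $\psi_j\psi_k$ has sum zero and $|\psi_j\psi_k|$ has sum at most $4$. So we get $O(1)$, and there are $O(D^2)$ such $k$.

\medskip
(4) If $\omega_k\ne\omega_j$ and $P_k\ne P_j$, then $\psi_j\psi_k$ is a linear combination of at most four indicator functions of residue classes. Their moduli $q$ lie in $\{1,p_j,p_k,p_jp_k\}$, and their coefficients are $O(q/D^2)$. By \eqref{orth} we get $O(\delta^3M/D^2)$.

\medskip
Since $D^2\le M/D$, these estimates give
$$\sum_k|\langle v_j,v_k\rangle|\lesssim\frac MD+Z\,\frac{\delta^3M}{D^2}.$$
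Now \eqref{halasz} yields
$$Z^2\,\frac{\delta^2M^2}{D^2}\lesssim Z\,\frac{M^2}D+Z^2\,\frac{\delta^3M^2}{D^2}.$$
The last term is absorbed on the left, and \eqref{Z} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
For $\omega=(p,r)$ the map $T_\omega$ is a covering of degree $p^K$. Hence, for measurable $\Phi\ge0$,
\begin{equation}\label{unfold}
\int_{\T^n}m_\omega(g)\Phi(g)\,dg=p^K\int_A\Phi(T_\omega f)\,df.
\end{equation}
Let $m$ be the average of $m_\omega$ over $\Omega$. Taking $\Phi=1_{A_-}$ and using Lemma \ref{down}, we find
$$\int_{A_-}m\ge\tfrac12D^K|A|.$$
Next we take $\Phi=m_{\omega'}$, average over $\omega$ and $\omega'$, and use Lemma \ref{glue}. The first term on the right of that lemma has integral at most $l^K|A_+|$ in $f$. Thus
$$\int_{\T^n}m^2\lesssim D^{2K}|A_+|+D^K\,\frac{\log D}{\delta^2D}\,|A|.$$
By Cauchy--Schwarz,
$$|A|^2\lesssim|A_-|\Big(|A_+|+D^{-K}\,\frac{\log D}{\delta^2D}\,|A|\Big).$$
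Multiplying by $N^{2K}$ finishes the proof.
\end{proof}

\section{The iteration scheme}

We now pass to exponents. For $t>0$, let $\phi(t)$ be the supremum of
$$\limsup_{j\to\infty}\frac{\log\nu(N_j,\delta_j)}{\log(1/\delta_j)}$$
over all sequences with $\delta_j\to0$ and $\log N_j/\log(1/\delta_j)\to t$. Define $\phi^\flat(t)$ in the same way from $\nu^\flat$, allowing the value $-\infty$.

Completing the sum gives
$$F^*(f;N)\lesssim\int_0^1|F(f+\gamma x;N)|\min(N,\|\gamma\|^{-1})\,d\gamma.$$
So \eqref{vmvt} implies $\nu(N,\delta)\lesssim_\epsilon N^\epsilon\delta^{-2K}$. This bound, Lemma \ref{major}(ii) and \eqref{weyl} translate into
\begin{align}
\phi^\flat(t)\le\phi(t)&\le2K,&&t>0,\label{p1}\\
\phi(t)&\le\max(\phi^\flat(t),K+4),&&t>2,\label{p2}\\
\phi^\flat(t)&=-\infty,&&t>5n^2.\label{p3}
\end{align}

Call a pair $(t,d)$ \emph{admissible} if there is an integer $1\le i\le n$ with
$$d>6,\qquad di^3>3n^2,\qquad t>6id.$$
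Increasing $t$ preserves admissibility. For admissible $(t,d)$, Theorem \ref{convex} with $D=\lceil\delta^{-d}\rceil$ gives
\begin{equation}\label{p4}
2\phi(t)\le\phi(t-d)+\max\big(\phi(t+d),\;\phi(t)-d+2\big).
\end{equation}
The same holds for $\phi^\flat$ if $t>20n$.

Suppose that $\phi(t)>\phi(t-d)-d+2$. Then $\phi(t)$ is finite, and the maximum in \eqref{p4} cannot be its second entry. Hence $\phi(t+d)>\phi(t)-d+2$. By induction,
\begin{equation}\label{persist}
\phi(t+jd)>\phi(t+(j-1)d)-d+2\qquad\text{for all }j\ge0.
\end{equation}
The same reasoning applies to $\phi^\flat$, and there the conclusion contradicts \eqref{p3}. We have shown that
\begin{equation}\label{flat}
\phi^\flat(t)\le\phi^\flat(t-d)-d+2\qquad\text{if $(t,d)$ is admissible and }t>20n.
\end{equation}

For $t\le20n$ we do not know that restrictions of minor arc peaks stay on the minor arcs. In that range we count all the peaks. Put $t_0=100n^{2/3}$ and
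$$\Delta(t)=\begin{cases}\phi(t)+t-2K,&t\le20n,\\ \phi^\flat(t)+t-2K,&t>20n.\end{cases}$$

\begin{proposition}\label{step}
If $(t,d)$ is admissible and $t>t_0$, then
$$\Delta(t)\le\max(\Delta(t-d)+2,\;0).$$
\end{proposition}

\begin{proof}
For $t>20n$ this follows from \eqref{flat} and $\phi^\flat\le\phi$.

Let $t_0<t\le20n$, which forces $n>125$. Assume that $\Delta(t)>\Delta(t-d)+2$, so that \eqref{persist} holds. Let $t'$ be the first of the numbers $t+jd$ to exceed $20n$. As $d<t/6$, we have $t'\le24n$. By \eqref{persist} and \eqref{flat},
$$\phi(t')>\phi(t'-d)-d+2\ge\phi^\flat(t'-d)-d+2\ge\phi^\flat(t').$$
Thus \eqref{p2} gives $\phi(t')\le K+4$. Using \eqref{persist} once more,
$$\phi(t)+t\le\phi(t')+t'\le K+4+24n\le2K.$$
That is, $\Delta(t)\le0$.
\end{proof}

\section{The proof of Theorem \ref{main}}

We claim that
\begin{equation}\label{final}
\phi^\flat(t)\le2K+129n^{2/3}-t,\qquad0<t\le5n^2.
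\end{equation}
It is enough to show that $\Delta(t)\le129n^{2/3}$. For $t\le t_0$ we have $\Delta(t)\le t_0$, by \eqref{p1}. For $t>t_0$ choose
$$i=\Big\lceil\frac{5n}{\sqrt t}\Big\rceil,\qquad d=\frac t{7i}.$$
Then $i\le1+\frac12n^{2/3}\le n^{2/3}$, so $d>\frac{100}7$. Also $di^3=\frac{ti^2}7\ge\frac{25}7n^2$ and $t=7id$. Hence $(t,d)$ is admissible.

We replace $t$ by $t-d$ and repeat, until we first reach $(0,t_0]$. At each step
$$\frac1d\le\frac7t+\frac{35n}{t^{3/2}},\qquad\text{and so}\qquad1\le\int_{t-d}^t\Big(\frac7u+\frac{35n}{u^{3/2}}\Big)du.$$
The number of steps is therefore at most
$$1+\int_{t_0}^{5n^2}\Big(\frac7u+\frac{35n}{u^{3/2}}\Big)du\le1+7\log(n^{4/3})+7n^{2/3}\le1+14n^{2/3}.$$
Proposition \ref{step} now gives
$$\Delta(t)\le t_0+2(1+14n^{2/3})\le129n^{2/3},$$
which proves \eqref{final}.

Suppose that Theorem \ref{main} is false. Since $|F|\le F^*$, there is a sequence $(N_j,\delta_j)$ with
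$$\nu^\flat(N_j,\delta_j)\,N_j\,\delta_j^{2K+130n^{2/3}}\to\infty.$$
The trivial bound $\nu^\flat(N,\delta)\le N^K$ shows that $N_j\to\infty$, and that $\delta_j\ge N_j^{-1}$ for large $j$. By \eqref{weyl} we also have $\delta_j\le N_j^{-1/(5n^2)}$ for large $j$. Along a subsequence, $\log N_j/\log(1/\delta_j)$ thus converges to some $t\in[1,5n^2]$. For this $t$,
$$\phi^\flat(t)\ge2K+130n^{2/3}-t,$$
in contradiction with \eqref{final}. \qed

\end{document}
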